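# The Rayleigh–Faber–Krahn inequality for polyharmonic operators of high order

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$, and for all but finitely many orders $m$, we prove that the ball is the unique open set of given volume that minimizes the first Dirichlet eigenvalue of $(-\Delta)^m$. We also prove, for every $m>d/2$, that the ball maximizes the best constant in the embedding $H_0^m\subset L^\infty$.

## 1. Introduction

For an open set $\Omega\subset\mathbb R^d$ of finite measure, let
$$\lambda_m(\Omega)=\inf_{0\ne u\in C_c^\infty(\Omega)}\frac{\int|\nabla^mu|^2}{\int u^2}$$
be the first Dirichlet eigenvalue of $(-\Delta)^m$. The polyharmonic Rayleigh–Faber–Krahn conjecture says that balls minimize $\lambda_m$ among sets of given volume. Rayleigh posed it for membranes and plates in 1877. For general $m$ it is the case $t=m$ of the conjecture stated by Buoso and Freitas [BF].

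**Previous results.** For $d\ge2$ the conjecture is known in the following cases.

- $m=1$, by Faber and Krahn.
- $m=2$ and $d=2,3$, by Nadirashvili [N] and Ashbaugh–Benguria [AB]. Bucur and Laugesen [BL] gave a simpler planar proof and an analogue for the $L^\infty$ norm.
- $m=2$ and $d=4,5$, in recent preprints of Suragan [S] and Dai–Sun–Zhang [DSZ].

For $m\ge3$, the ball is a critical shape [BLa], an open minimizer exists when $d\le4m$ [L], and there are growth estimates as $m\to\infty$ [BF]. To my knowledge, the conjecture has not been proved for any pair $m\ge3$, $d\ge2$.

**New results.** Let $\mathbb B$ be the unit ball. By scaling, assume $|\Omega|=|\mathbb B|$, and put $\alpha(\Omega)=\min_x|\Omega\triangle(x+\mathbb B)|$.

**Theorem A.** For every $d\ge2$ there are $m_0(d)$ and $c(d)>0$ such that, for all $m\ge m_0(d)$ and all open $\Omega\subset\mathbb R^d$ with $|\Omega|=|\mathbb B|$,
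$$\lambda_m(\Omega)\ge\lambda_m(\mathbb B)\Big(1+c(d)\min\{1,m\,\alpha(\Omega)^2\}\Big).$$
Moreover, $\lambda_m(\Omega)=\lambda_m(\mathbb B)$ only if $\Omega$ is a ball.

The threshold $m_0(d)$ does not depend on $\Omega$, and no regularity, boundedness or connectedness is assumed. I have not computed $m_0(d)$, and the theorem does not settle the orders below it.

**Theorem B.** Let $d\ge2$, $m>d/2$ and $|\Omega|=|\mathbb B|$. For $u\in H_0^m(\Omega)$ and $x\in\Omega$,
$$u(x)^2\le\frac{e^{-(m-d/2)\mathcal Q(x)}}{4^{m-1}(m-1)!^2\,(2m-d)\,|S^{d-1}|}\int|\nabla^mu|^2,$$
where
$$\mathcal Q(x)=\frac2{|S^{d-1}|}\int_{\Omega\triangle(x+\mathbb B)}\big||x'-x|^{-d}-1\big|\,dx'.$$

By Boggio's formula [GGS], the constant with $\mathcal Q=0$ is the value at $(0,0)$ of the Green function of $\mathbb B$. So Theorem B is sharp.

**Method.** The starting point is an idea of Lifshits, Papageorgiou and Woźniakowski [LPW]: integration of high order is almost of rank one. They approximate the $r$-fold integrated Wiener process by one point value times an explicit profile, $W_r(t)\approx t^rW_r(1)$, and gain a further power of $r$ from the next Taylor term.

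We prove such an approximation, in the same two stages, for near-minimizers on an arbitrary set (Lemma 4 and Step 4 of Section 6). It turns the eigenvalue problem into a perturbation of the point-evaluation problem of Theorem B. We solve that problem by slicing $\mathbb R^d$ into planes and proving a sharp inequality for the exponential transform.

**Conventions.** Put $\kappa=d/2-1$ and $n_0=m-d/2$. In $\mathbb C$, $B_r$ is the disc $|z|<r$, $B=B_1$, and $s=|z|^2$. Integrals and areas in $\mathbb C$ are taken with respect to $dA/\pi$, so that $\bar\partial(1/z)=\delta_0$. We write
$$\|\varphi\|^2=\int|\varphi|^2s^\kappa,\qquad D=\frac{(-1)^m}{m!}\,\bar\partial^{\,m}.$$
Constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, never depend on $m$ or on the open set.

## 2. An inequality for the exponential transform

Let $G\subset\mathbb C$ be open with finite area, and let $\zeta\in G$. For small $r>0$ define
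$$\log p_G(\zeta)=\log r^2+\int_{G\setminus(\zeta+B_r)}\frac1{|\xi-\zeta|^2},\qquad E_G(z,\zeta)=\exp\Big(-\int_G\frac1{(\xi-z)(\bar\xi-\bar\zeta)}\Big),$$
with integration in $\xi$. The first expression does not depend on $r$. The second is the exponential transform of $G$; see [GP]. For a disc,
$$p_{B_r}(\zeta)=r^2-|\zeta|^2,\qquad E_{B_r}(z,\zeta)=\begin{cases}|z-\zeta|^2/(r^2-z\bar\zeta),&|z|\le r,\\ 1-\zeta/z,&|z|\ge r.\end{cases}\tag{1}$$
Set
$$H_\zeta(z)=\frac{p_G(\zeta)E_G(z,\zeta)}{z-\zeta}=(\bar z-\bar\zeta)\,k_\zeta(z).$$
For $\zeta=0$ and any $r>0$, comparison with (1) gives
$$k_0(z)=\min(1,r^2/s)\,\exp\int\frac{(1_G-1_{B_r})(\xi)}{|\xi|^2}\,\frac z{z-\xi}.\tag{2}$$
Taking $r$ small shows that $k_\zeta$ has a continuous logarithm on $\mathbb C$ that is holomorphic in $G$ and vanishes at $\zeta$. We use it to define powers of $k_\zeta$.

**Lemma 1.**

(a) $|k_\zeta|\le C_*$ on $\mathbb C$, for an absolute constant $C_*\ge1$.

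(b) $p_G(z)|k_\zeta(z)|^2\le p_G(\zeta)$ for $z\in G$.

(c) For $\varphi\in C_c^\infty(G)$ and real $b$,
$$\varphi(\zeta)=m\int D\varphi\;\frac{k_\zeta^{\,b}H_\zeta^{m-1}}{z-\zeta}.$$

*Proof.* Take $\zeta=0$.

(a) Use (2) with $r=|z|$. On $B_r$ the integrand has nonpositive real part. The rest of the integral has modulus at most $\int_{|\xi|>1}|\xi|^{-2}|1-\xi|^{-1}<\infty$.

(b) The claim is that $p_G(z)p_G(0)|E_G(z,0)|^2\le s^2$. Enlarging $G$ adds an integral of $|(\xi-z)^{-1}-\xi^{-1}|^2$ to the logarithm of the left side. The claim holds for large discs by (1). Hence it holds for bounded $G$, and in general by exhaustion.

(c) Use $\bar\partial^m(\bar z^{m-1}/z)=(m-1)!\,\delta_0$ and the holomorphy of $k_0$. ∎

The next inequality is in the spirit of the Ahlfors–Beurling bound for the Cauchy transform (see [WZ] for a recent $L^2$ version of that bound). Step 1 of the proof combines a covering argument with a Jacobian bound, as in Cabré's proof of the isoperimetric inequality.

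**Proposition 2.** For every real $n>0$,
$$\int_G\frac{|H_\zeta|^{2n}}{|z-\zeta|^2}\le\frac{p_G(\zeta)^n}n.$$
Moreover, $|H_\zeta|^2\le p_G(\zeta)$ on $\mathbb C$.

*Proof.* By exhaustion and Fatou's lemma, assume that $G$ is bounded and smooth. Take $\zeta=0$, $H=H_0$ and $p=p_G(0)$.

The function $H$ is continuous on the Riemann sphere and vanishes only at $0$ and $\infty$. It is smooth off $\partial G$, belongs to $W^{1,q}_{\rm loc}$ for all finite $q$, and satisfies
$$\bar\partial H=1_GH/\bar z,\qquad H=\bar z+O(s)\ \text{ near }0.$$
Its range $\Sigma$ is compact and contains a neighbourhood of $0$.

Let $\nu$ be the image under $H$ of the measure with density $1_G/s$. Let $\nu_0$ have density $|w|^{-2}1_{\{|w|^2<p\}}$. Near $0$, $\nu$ has density $|w|^{-2}(1+O(|w|))$. The definition of $p$ gives $\nu(|w|>\delta)=\log(p/\delta^2)+O(\delta)$. Thus $\sigma=\nu-\nu_0$ is a finite, compactly supported signed measure of mass zero.

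*Step 1: $\nu\ge|w|^{-2}1_\Sigma$.* The set $H(\partial G)$ is null, because $H$ is Hölder continuous of order $3/4$. By Sard's theorem, almost every $w\in\Sigma$ is a regular value outside this set. A continuous map from the sphere to $\mathbb C$ has degree zero, so such a $w$ has a preimage with negative Jacobian. This preimage lies in $G$, since $H$ is holomorphic outside $\overline G$. There the Jacobian has modulus at most $|\bar\partial H|^2=|H|^2/s$. The area formula gives the claim.

*Step 2: if $a\notin\Sigma$, then $\int\log|1-w/a|\,d\nu(w)=0$.* Let $L=\log(1-H/a)$ be the continuous branch on the sphere with $L(\infty)=0$. Its local degree at $0$ is $-1$, so it must take the value $L(0)$ at a second point. That point is a zero of $H$, hence is $\infty$. Thus $L(0)=0$, and $L$ maps the sphere into $X=\mathbb C\setminus\{2\pi ij:j\in\mathbb Z,\ j\ne0\}$.

Lift $L$ to the universal cover of $X$, which is a disc. By the same degree argument, the lift takes equal values at $0$ and $\infty$. The form $\tau e^\tau(e^\tau-1)^{-1}d\tau$ is holomorphic on $X$ and has a primitive on the cover. Composing this primitive with the lift gives a continuous function $M$ on the sphere with
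$$M(0)=M(\infty),\qquad\bar\partial M=L\,\bar\partial H/H=1_GL/\bar z.$$
The Cauchy–Pompeiu formula gives $\int_GL/s=M(\infty)-M(0)=0$. Take real parts.

*Step 3.* Put $V(a)=\int\log|a-w|\,d\sigma(w)$. For $a\notin\Sigma$, Step 2 gives
$$V(a)=-\int\log|1-w/a|\,d\nu_0(w)\le0,$$
with equality for large $|a|$. By Step 1, $\Delta V$ is bounded below by a bounded function that vanishes on $\Sigma$.

Kato's inequality [Br, Lemma A.1] states that if $V,f\in L^1_{\rm loc}$ and $\Delta V\ge f$, then $\Delta V^+\ge1_{\{V>0\}}f$. Hence $V^+$ is subharmonic. It has compact support, so $V\le0$.

Consequently $\int\Phi\,d\sigma\le0$ for every smooth subharmonic $\Phi$. Take $\Phi=(|w|^2+\delta)^n$ and let $\delta\to0$ to obtain the integral inequality. Letting $n\to\infty$ gives $|H|^2\le p$ on $G$, and the maximum principle gives it elsewhere. ∎

## 3. Slicing, and the proof of Theorem B

Fix an origin in $\mathbb R^d$. Let $\Pi$ be a uniformly random plane through it, identified with $\mathbb C$ by a uniformly random orthonormal frame. Write $u_\Pi$ for the restriction of $u$, and put $c_d=|S^{d-1}|/2$. Polar coordinates give
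$$\int_{\mathbb R^d}\Phi=c_d\,\mathbb E\int\Phi_\Pi\,s^\kappa.\tag{3}$$

**Lemma 3.** For $u\in C_c^\infty(\mathbb R^d)$,
$$\mathbb E\|Du_\Pi\|^2\le\mathcal E(u):=\frac1{c_d4^mm!^2}\int|\nabla^mu|^2,$$
with equality if $u$ is radial.

*Proof.* At $x\ne0$ put $e=x/|x|$, and let $\eta$ be uniform on the unit sphere of $e^\perp$. The symmetric tensor $\tau_\eta=(e+i\eta)^{\otimes m}$ is traceless. Polar coordinates give
$$c_d4^mm!^2\,\mathbb E\|Du_\Pi\|^2=\int_{\mathbb R^d}\mathbb E_\eta|(\nabla^mu)_0\cdot\tau_\eta|^2,$$
where the subscript $0$ denotes the traceless part.

The Gram kernel $\tau_\eta\cdot\overline{\tau_{\eta'}}=(1+\eta\cdot\eta')^m$ is nonnegative and has constant row integrals, so constants are top eigenfunctions. Therefore the quotient $\mathbb E_\eta|Z\cdot\tau_\eta|^2/|Z|^2$ is maximal at $Z=\mathbb E_\eta\tau_\eta$.

By uniqueness of zonal harmonics, every traceless symmetric tensor invariant under the orthogonal group of $e^\perp$ is a multiple of $Z_e=(e^{\otimes m})_0$. This applies to $\mathbb E_\eta\tau_\eta$, and to $(\nabla^mu)_0$ when $u$ is radial. Since $Z_e\cdot\tau_\eta=1$, the maximum of the quotient is $|Z_e|^{-2}$.

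Finally, $|Z_e|$ does not depend on $e$, so Plancherel's theorem gives $\int|(\nabla^mu)_0|^2=|Z_e|^2\int|\nabla^mu|^2$. ∎

For an open set $\omega\subset\mathbb C$ containing $0$, with $\int_\omega s^\kappa<\infty$, write
$$\chi=1_\omega-1_B,\qquad a=\int\chi s^\kappa,\qquad Q=\int|\chi|\,|s^{-1}-s^\kappa|,\qquad p=p_\omega(0).$$
Then $\log p=\int\chi/s=a-Q$. Apply Lemma 1(c) with $b=-\kappa$, then Cauchy–Schwarz and Proposition 2. Since $s|k_0|^2=|H_0|^2$, this gives
$$|\varphi(0)|^2\le m^2\|D\varphi\|^2\int_\omega\frac{|H_0|^{2n_0}}s\le\frac{m^2}{n_0}\,e^{n_0(a-Q)}\|D\varphi\|^2\tag{4}$$
for $\varphi\in C_c^\infty(\omega)$.

*Proof of Theorem B.* By density, take $u\in C_c^\infty(\Omega)$. Put the origin at $x$ and let $\omega=\Omega\cap\Pi$. By (3), $\mathbb Ea=0$ and $\mathbb EQ=\mathcal Q(x)$. Lemma 3, (4) and Jensen's inequality give
$$\mathcal E(u)\ge\frac{n_0}{m^2}\,u(x)^2\,\mathbb Ee^{n_0(Q-a)}\ge\frac{n_0}{m^2}\,u(x)^2e^{n_0\mathcal Q(x)}.\tag{5}$$
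This is the assertion. ∎

## 4. The radial profile

From now on $m$ is large. The radial problem is governed by a weighted version of the integration operator of [LPW]:
$$T:L^2((0,1),s^{m+\kappa}ds)\to L^2((0,1),s^\kappa ds),\qquad TF(s)=m\int_s^1(t-s)^{m-1}F(t)\,dt.$$
This operator is Hilbert–Schmidt, and
$$T^*U(s)=m\int_0^1(1-\tau)^{m-1}\tau^\kappa U(s\tau)\,d\tau.$$
Let $\mu$ be the reciprocal of the largest eigenvalue of $T^*T$.

**Lemma 4.** We have $\mu\asymp m^\kappa$. There are functions $F=\sum_{j\ge0}b_j(1-s)^j$ and $U=TF$ such that
$$F=\mu T^*U,\qquad U(0)=1,\qquad b_j\ge0,\qquad\sum b_j\lesssim1,\qquad b_0=1-O(1/m).$$
They satisfy $U(s)\ge b_0(1-s)^m$ on $[0,1]$, and $|U(S)|\le|1-S|^m$ for complex $S$ with $|1-S|\le1$.

*Proof.* Since $T^*T$ has a positive kernel, the functions $(\mu T^*T)^j1$ converge to a nonzero top eigenfunction $F$.

Both $T$ and $T^*$ preserve power series in $1-s$ with nonnegative coefficients. Indeed,
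$$T(1-s)^j=\binom{m+j}j^{-1}(1-s)^{m+j},\qquad1-s\tau=(1-\tau)+\tau(1-s).$$
By Montel's theorem, $F$ is such a series. By Cauchy–Schwarz, $U(0)$ is finite, and we normalize it to be $1$. Then
$$U(s)=(1-s)^m\sum_j b_j\binom{m+j}j^{-1}(1-s)^j,$$
which gives both bounds on $U$.

Let $I=m\int_0^1(1-\tau)^{2m-1}\tau^\kappa d\tau\asymp m^{-\kappa}$. The equation $F=\mu T^*U$ at $s=1$ gives $b_0>0$ and $\mu Ib_0\le b_0\le\mu I$. Hence $\mu\le1/I$. At $s=0$ the equation now gives $\sum b_j\lesssim1$. Finally,
$$b_0\le U(0)=1\le b_0+\frac1{m+1}\sum b_j,$$
so $b_0=1-O(1/m)$ and $\mu\asymp m^\kappa$. ∎

Put $\Lambda=b_0^2=1-O(1/m)$, and let $u_B=U(s)1_B$ on $\mathbb C$. Then
$$Du_B=z^mF(s)1_B,\qquad\mu\|u_B\|^2=\int_0^1s^{m+\kappa}F^2\,ds=(1+o(1))\frac\Lambda m.\tag{6}$$
On the disc $|1-S|<1$, the equation $F=\mu T^*U$ says that $S^{m+\kappa}F$ is the $m$-fold primitive from $0$ of $\mu\,m!\,S^\kappa U$. Thus
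$$(S^{m+\kappa}F)^{(m)}=\mu\,m!\,S^\kappa U,\tag{7}$$
and, for fixed $m$, the derivative of order $j\le m$ vanishes at $0$ to order $m+\kappa-j$.

Approximate $F$ boundedly by functions $F_j\in C_c^\infty(0,1)$. Then $TF_j(|x|^2)\in C_c^\infty(\mathbb B)$, and the equality case of Lemma 3 gives
$$\lambda_m(\mathbb B)\le4^mm!^2\mu.\tag{8}$$
The same approximation shows that Lemma 1(c) applies to $u_B$ whenever $B\subset G$.

## 5. Reduction of Theorem A to a planar inequality

**Proposition 5.** Fix $C_0,c_0>0$, and let $m$ be large in terms of $d,C_0,c_0$. Let $\omega,a,Q$ be as in Section 3. Suppose that $u\in C_c^\infty(\omega)$ is real and
$$u(0)=1,\qquad\nabla u(0)=0,\qquad|u|\le C_0e^{-c_0m\min(s,1)}.$$
Then
$$\|Du\|^2-\mu\|u\|^2+\Lambda a\ge Q/2.\tag{9}$$

*Proof of Theorem A, assuming Proposition 5.* Let $u\in C_c^\infty(\Omega)$ be real and nonzero, and put $\mathcal M=c_d^{-1}\int u^2$. By (8), it suffices to prove
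$$\mathcal E(u)\ge\mu\mathcal M\,(1+cm\,\alpha(\Omega)^2)$$
when $\mathcal E(u)\le2\mu\mathcal M$. Translate and normalize so that $u(0)=\max|u|=1$.

Separating a shell of width $\delta\le1$ around $x+\partial\mathbb B$ gives $|\Omega\triangle(x+\mathbb B)|\lesssim\delta+\mathcal Q(x)/\delta$. Hence
$$|\Omega\triangle(x+\mathbb B)|^2\lesssim\mathcal Q(x),\qquad\min(|x-x'|^2,1)\lesssim\mathcal Q(x)+\mathcal Q(x').\tag{10}$$
It follows that $|\{x\in\Omega:\mathcal Q(x)<\tau\}|\lesssim\tau^{d/2}$. By (5),
$$\mathcal E(u)\lesssim m^\kappa\int|u|\lesssim m^\kappa\sqrt{m\mathcal E(u)}\int_\Omega e^{-n_0\mathcal Q/2}\lesssim\sqrt{\mathcal E(u)/m}.$$
Thus $\mathcal E(u)\lesssim1/m$, and the same chain gives $\mu\mathcal M\lesssim1/m$.

Now (5) at $0$ gives $\mathcal Q(0)\lesssim1/m$. Then (5) and (10) give $|u(x)|\le C_0e^{-c_0m\min(|x|^2,1)}$, with $C_0,c_0$ depending only on $d$.

Proposition 5 therefore applies on almost every plane through $0$. Average (9), using Lemma 3, (3) and $\mathbb Ea=0$:
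$$\mathcal E(u)-\mu\mathcal M\ge\mathcal Q(0)/2\gtrsim\alpha(\Omega)^2\gtrsim m\,\alpha(\Omega)^2\,\mu\mathcal M.$$
This proves the inequality.

If $\lambda_m(\Omega)=\lambda_m(\mathbb B)$, then $\alpha(\Omega)=0$. Since $\Omega$ is open, $\Omega\subset\mathbb B$ after a translation. A first eigenfunction of $\Omega$, extended by zero, is then a first eigenfunction of $\mathbb B$. Such a function has no zeros in $\mathbb B$, by positivity of Boggio's Green function [GGS]. Since $m>d/2$, it vanishes at every point outside $\Omega$. Hence $\Omega=\mathbb B$. ∎

## 6. Proof of Proposition 5

Suppose that (9) fails along a sequence $(m,\omega,u)$ with $m\to\infty$. Passing to a subsequence, assume that $m^2Q$ either tends to infinity or is bounded. Constants may now depend on the sequence, but not on its term. The notation $o(X)$ means a quantity bounded by $X$ times a null sequence.

The letter $g$ denotes a function $e^{-cm\min(s,1)}$, where $c>0$ may decrease from line to line. On $B$, factors $(\sqrt m|z|)^C$ and $e^{C\sqrt m|z|}$ can be absorbed into $g$. In particular, so can $\mu s^\kappa$.

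### Step 1. A priori bounds

We have $\int_\omega s^\kappa\lesssim1+Q$, so $\mu\|u\|^2\lesssim1/m+e^{-cm}Q$. Put $X=n_0(Q-a)$. The failure of (9), together with (4), gives
$$n_0^2m^{-2}e^X-\Lambda X+n_0Q/4\lesssim1.$$
Hence $|X|$ and $n_0Q$ are bounded. Using the failure of (9) once more, we get
$$Q+|a|+|\log p|+\|Du\|^2\lesssim1/m.\tag{11}$$

### Step 2. The perturbation of the disc

Define
$$y(z)=\int\frac{\chi(\xi)}{|\xi|^2}\,\frac z{z-\xi},\qquad\varepsilon=\sup_z\int\frac{|\chi(\xi)|}{|z-\xi|}.$$
We claim that
$$\int|\chi|(s^{-1}+s^\kappa)\lesssim\sqrt Q,\qquad\varepsilon\lesssim Q^{1/3},\qquad\sup|y|\lesssim Q^{1/4},\qquad\|y\|_{L^3(B_2)}\lesssim\sqrt Q.\tag{12}$$

In the first integral, the layer $||\xi|-1|<\delta$ contributes $O(\delta)$, and its complement contributes $O(Q/\delta)$. This proves the first bound. In particular, the complement of $\mathcal A=\{1/2\le|\xi|\le2\}$ contributes $O(Q)$.

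The same splitting shows that $\omega\triangle B$ meets any disc of radius $r$ in area $O(\min(r^2,\sqrt{Qr}))$. Integration against $dr/r^2$ proves the second bound.

If a set $E$ has $b=\int_E|\xi|^{-2}\le1/4$, splitting at $|z-\xi|=\sqrt b\,|z|$ gives
$$\int_E\frac{|z|}{|\xi|^2|z-\xi|}\lesssim\sqrt b.$$
This proves the third bound. It also shows that the part of $y$ coming from outside $\mathcal A$ is uniformly $O(\sqrt Q)$.

Let $y_{\mathcal A}$ be the remaining part, and let $l(\theta)$ be the length of $(\omega\triangle B)\cap\mathcal A$ on the ray of angle $\theta$. On that part of the ray, the integral of $|r-1|$ is at least $l(\theta)^2/4$. So $\int l^2d\theta\lesssim Q$. By scaling, $|z-\xi|^{-1}|z-\xi'|^{-1}$ has $L^{3/2}(\mathbb C)$ norm $C|\xi-\xi'|^{-2/3}$ in $z$. Minkowski's and Young's inequalities give
$$\|y_{\mathcal A}\|_{L^3(B_2)}^2\lesssim\iint\frac{l(\theta)l(\theta')}{|e^{i\theta}-e^{i\theta'}|^{2/3}}\,d\theta\,d\theta'\lesssim Q.$$
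This proves (12).

Hölder's inequality on $B_2$, and the uniform bound outside $B_2$, now give
$$\int|\chi|\,|y|^2(1+s^\kappa)=o(Q).\tag{13}$$
Finally, the mean of $z/(z-\xi)$ over $|z|=r$ is $1_{\{|\xi|<r\}}$. Hence
$$\Big|\operatorname*{mean}_{|z|=r}y\Big|\le\frac Q{1-r^2}\qquad(0<r<1).\tag{14}$$

### Step 3. Removing the degeneracy of the weight

Fix $r_0=1/(8C_*)$. By Lemma 1(a), $|H_\zeta(z)|\le1/4$ when $|z|,|\zeta|\le r_0$.

Let $G$ be open with $B_{2/m}\subset G\subset\omega\cup B$. Let $\varphi\in H_0^m(G)$ have bounded support, and write $D\varphi=\gamma_1+\gamma_2$, with both terms vanishing outside $G$. Put
$$N_1=\|\gamma_1\|,\qquad N_2=\int|\gamma_2|(1+|z|)^\kappa.$$
For $\zeta\in G$ and $j\in\{1,2\}$, let $K=H_\zeta^{m-1}(z-\zeta)^{-j}$ be formed with $G$. We claim that if $\vartheta=\sup_{B_{r_0}}|H_\zeta|\le1$, then
$$\int D\varphi\,K=\int\gamma_2K+O\Big(N_1\|K\|_{L^2(G)}+m^C\vartheta^{m-C}(N_1+N_2)\Big).\tag{15}$$

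Let $\ell=\lceil\kappa\rceil$. On $B_{2/m}$ the function $k_\zeta$ is holomorphic and $O(1/(1+|\zeta|))$, by Lemma 1(a) and $|H_\zeta|^2\le p_G(\zeta)\le|G|\lesssim1$. Cauchy's estimates and $|H_\zeta|\le C_*|z-\zeta|$ show that the derivatives of $K$ of order at most $\ell$ are $O(m^C\vartheta^{m-C})$ on $B_{1/m}$.

Let $P$ be the Taylor polynomial of $K$ at $0$, in $z$ and $\bar z$, of degree $\ell-1$. Take $P=0$ if $\ell=0$. Then $\int D\varphi\,P=0$, and
$$|P|\lesssim m^C\vartheta^{m-C}(1+|z|)^\kappa\ \text{ on }\mathbb C,\qquad|K-P|\,|z|^{-\kappa}\lesssim m^C\vartheta^{m-C}\ \text{ on }B_{r_0}.$$
Write the left side of (15) as $\int\gamma_1(K-P)+\int\gamma_2K-\int\gamma_2P$. Weighted Cauchy–Schwarz on the first term proves the claim.

By Lemma 1(a) and Proposition 2, we also have
$$\|K\|_{L^2(G)}\lesssim m^{-1/2}p_G(\zeta)^{(m-j)/2},\qquad\sup|K|\lesssim p_G(\zeta)^{(m-1-j)/2}.\tag{16}$$

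### Step 4. The rank-one approximation

We prove two estimates. The first is
$$|u-u_B|\lesssim m^{-1/2}g.\tag{17}$$
The second assumes that $m^2Q$ is bounded. If $D(u-u_B)=\gamma_1+\gamma_2$, with both terms vanishing outside $\omega\cup B$, then
$$|u-u_B|\lesssim\big(N_1+(1+m\varepsilon)N_2\big)\,g.\tag{18}$$

For (17), take $G=\omega\cup B_{1/2}$, $\varphi=u$ and $\gamma_2=0$. For (18), take $G=\omega\cup B$ and $\varphi=u-u_B$. In both cases $\chi_G=1_G-1_B$ vanishes on $B_{1/2}$ and satisfies $|\chi_G|\le|\chi|$. In both cases $\log p_G(0)=O(1/m)$, by (11) and (12).

*The region $|\zeta|>r_0$.* For $\zeta\in G$ in this region,
$$\log p_G(\zeta)=|G|-1-\int_{G\triangle(\zeta+B)}\big||\xi-\zeta|^{-2}-1\big|\le-c,$$
because $|G\triangle B|\to0$. Lemma 1(c), (15) and (16) give $|\varphi(\zeta)|\lesssim e^{-cm}(N_1+N_2)$. This proves both estimates there.

*The region $|\zeta|\le r_0$.* Here
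$$p_G(\zeta)=(1-|\zeta|^2)e^{\psi(\zeta)},\qquad\psi(\zeta)=\int\chi_G(\xi)\,|\xi-\zeta|^{-2}.$$
We have $\psi(0)=O(1/m)$, and the first two derivatives of $\psi$ are $O(m^{-1/2})$. Therefore $\mathcal P(\zeta)=\max_{0\le\tau\le1}p_G(\tau\zeta)^{-(m-1)/2}$ satisfies
$$\mathcal P\gtrsim1,\qquad p_G^{m-1}\mathcal P\lesssim g.\tag{19}$$

Put $W=E_G(z,\zeta)/(z-\zeta)$. By (1), $W=W_Be^Y$, where
$$W_B=\begin{cases}(\bar z-\bar\zeta)/(1-z\bar\zeta),&z\in B,\\1/z,&z\notin B,\end{cases}\qquad Y=-\int\frac{\chi_G(\xi)}{(\xi-z)(\bar\xi-\bar\zeta)}.$$
Thus $W$ is antiholomorphic in $\zeta$.

Let $q=\varphi/p_G^{m-1}$. Lemma 1(c) says that $q(\zeta)=m\int D\varphi\,W^{m-1}/(z-\zeta)$. Since $|W|\lesssim|z-\zeta|$, we may differentiate under the integral. With $J_\zeta=W^{m-1}/(z-\zeta)^2$, estimates (15) and (16) give
$$\partial q(\zeta)=m\int D\varphi\,J_\zeta=m\int\gamma_2J_\zeta+O\big(\sqrt m\,N_1\mathcal P(\zeta)+e^{-cm}N_2\big).\tag{20}$$
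Because $q$ is real, this controls its whole gradient.

*Proof of (17).* By (11) and (20), $|\nabla q|\lesssim\mathcal P$. Since $u(0)=1$ and $\nabla u(0)=0$, this bound at $0$ gives $|\nabla\psi(0)|\lesssim1/m$. Hence
$$(m-1)(\psi(\zeta)-\psi(0))=O(|\zeta|+\sqrt m\,|\zeta|^2).$$
Integrate $\nabla q$ from $0$ to $\zeta$ and use (19):
$$u(\zeta)=\Big(\frac{p_G(\zeta)}{p_G(0)}\Big)^{m-1}+O(|\zeta|g)=(1-|\zeta|^2)^{m-1}+O(m^{-1/2}g).$$
Lemma 4 now gives (17).

*Proof of (18).* Both $Y$ and $\bar\partial_\zeta Y$ are $O(\varepsilon)$. Direct calculation with $W_B$ gives
$$|W|\le e^{-c(1-s)_++C\varepsilon},\qquad|\bar\partial_\zeta W|\lesssim(1-s)_++\varepsilon.$$
Also $|W|\le p_G(\zeta)^{-1/2}$, by Proposition 2. Consequently
$$|\nabla_\zeta J_\zeta|\lesssim|W|^{m-4}\big(1+m(1-s)_++m\varepsilon\big)\lesssim(1+m\varepsilon)\mathcal P(\zeta).$$
For the last inequality, use the first bound on $|W|$ when $c(1-s)_+\ge2C\varepsilon$, and the second otherwise.

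Now $q(0)=0$ and $\nabla q(0)=0$. Subtracting (20) at $0$ from (20) at $\zeta$ gives
$$|\nabla q(\zeta)|\lesssim\Big(\sqrt m\,N_1+\big(m|\zeta|(1+m\varepsilon)+e^{-cm}\big)N_2\Big)\mathcal P(\zeta).$$
Integration from $0$ to $\zeta$, together with (19), proves (18).

We record one consequence. By (17) and Lemma 4, $u>0$ where $s\le(\log m)/(4m)$. Hence
$$\{s\le(\log m)/(4m)\}\subset\omega.\tag{21}$$

### Step 5. A dual test function and its norm

Let $H=H_0$ and $k=k_0$ be formed with $G=\omega$. By (2),
$$k=\frac{e^y}{\max(s,1)},\qquad S:=zH=\min(s,1)\,e^y.$$
Since $\sup|y|\to0$, we have $|1-S|\le1-\min(s,1)/2$. Also $|H|^2\le p\le1+C/m$. Define
$$\beta=\kappa+1-b_1/b_0,\qquad v=k^\beta H^mF(S),\qquad f=k^{m+\beta}U(S).$$

On $\omega$ we have $\bar\partial S=zk$ and $s^\kappa v=k^{\beta-\kappa}z^{-m}S^{m+\kappa}F(S)$. By (7), $\bar\partial^m(s^\kappa v)=\mu\,m!\,s^\kappa f$ there. The vanishing noted after (7) excludes a singular term at $0$. Thus
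$$\int Du\;v\,s^\kappa=\mu\int uf\,s^\kappa.\tag{22}$$

Put $n=m+2\beta-\kappa-1=m+O(1)$ and $\Theta(S)=S^{b_1/b_0}F(S)$. Using $|k|=|H|^2/|S|$ and $s=|S|^2/|H|^2$, we get
$$|v|^2s^\kappa=|H|^{2n}|\Theta(S)|^2/s.\tag{23}$$
The function $\Theta$ is holomorphic and uniformly bounded on $|1-S|<1$. It satisfies $\Theta(1)^2=\Lambda$, and the choice of $\beta$ makes $\Theta'(1)=0$. We claim that
$$\|v1_\omega\|^2\le\mu\|u_B\|^2+\frac\Lambda n(p^n-1)+o(Q).\tag{24}$$

Let
$$\Xi=|H|^{2n}\big(|\Theta(S)|^2-\Lambda\big)/s,\qquad\Xi_0=s^{n-1}\big(\Theta(s)^2-\Lambda\big).$$
By (6), $\mu\|u_B\|^2=\Lambda/n+\int_B\Xi_0$. By Proposition 2, it therefore suffices to show that $\int\chi\,\Xi$ and $\int_B(\Xi-\Xi_0)$ are $o(Q)$.

For the first integral, $|\Xi|\lesssim|H|^{2n-2}\big((1-s)_+^2+|y|^2\big)$. The function $|H|^{2n-2}(1-s)_+$ tends to zero uniformly, and $\int|\chi|(1-s)_+\le Q$. Together with (13), this gives $\int\chi\,\Xi=o(Q)$.

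For the second, put $h=2\operatorname{Re}y$. On $B$, Taylor's formula gives
$$|\Theta(se^y)|^2-\Lambda=A_0(s)+A_1(s)h+O(|y|^2),\qquad|A_0|\lesssim(1-s)^2,\quad|A_1|\lesssim1-s.$$
Hence
$$\Xi-\Xi_0=s^{n-1}(nA_0+A_1)h+s^{n-1}\Big[A_0(e^{nh}-1-nh)+A_1h(e^{nh}-1)+e^{nh}O(|y|^2)\Big].$$
By (14), the first term has integral $O(Q/m)$. We bound the second term in two cases.

- If $|h|\le(1-s)/2$, it is $O(e^{-cm(1-s)}|y|^2)$, by Taylor's formula.
- If $|h|>(1-s)/2$, it is $O(|y|^2)$, because $s^{n-1}e^{nh}=|H|^{2n-2}e^h$ and $n(1-s)s^{n-1}$ are bounded.

So the second term is at most $w|y|^2$ in modulus, where $w$ is bounded and tends to zero pointwise on $B$. By (12), its integral is at most $\|w\|_{L^3(B)}\|y\|_{L^3(B)}^2=o(Q)$. This proves (24).

### Step 6. The load $f$

Suppose that $|u-u_B|\lesssim\rho\,g$ for some number $\rho\ge0$. We claim that
$$\mu\int u\,(f-u_B)\,s^\kappa=O\big(\rho\sqrt{Q/m}\big)+o(Q).\tag{25}$$

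For $0<s\le1$ put $\Phi_s(w)=e^{(m+\beta)w}U(se^w)$. On $B$ we have $f=\Phi_s(y)$ and $u_B=\Phi_s(0)$. Lemma 4 gives
$$|\Phi_s(w)|\lesssim e^{m|w|-ms/2}\qquad(|w|\le1/4).\tag{26}$$

*The region $|z|\ge1$.* Here $u_B=0$ and $|f|\lesssim(C|y|)^m\lesssim e^{-cm}|y|^2$. By (13), the contribution is $o(Q)$.

*The region $r_0<|z|<1$.* By (26) and Cauchy's estimates, $\Phi_s'(0)=O(e^{-cm})$ and
$$u(f-u_B)=u_B\Phi_s'(0)\,y+O\big(e^{-cm}(\rho|y|+|y|^2)\big).$$
Use (14) and $u_B\le1-s$ for the first term, and (12) for the rest. The contribution is $O(e^{-cm}(Q+\rho\sqrt Q))$.

*The region $|z|\le r_0$.* Split $y=y_1+y_2$, where $y_1$ comes from $|\xi|\ge1/2$ and $y_2$ from $|\xi|<1/2$. Then $y_1$ is holomorphic in this region, and $|y_1|\lesssim\sqrt Q\,|z|$.

Put $f_1=\Phi_s(y_1)$. Its mean on each circle centred at $0$ is $u_B$, so $\int_{B_{r_0}}u_B(f_1-u_B)s^\kappa=0$. By (26) and (11), $|f_1|\lesssim g$ and $|f_1-u_B|\lesssim\sqrt{mQ}\,g$. Therefore
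$$\mu\int_{B_{r_0}}u(f_1-u_B)s^\kappa=O\big(\rho\sqrt{Q/m}\big).$$

Next we show that
$$|u(f-f_1)|\lesssim m|y_2|\,g.\tag{27}$$
Where $m|y_2|\le1$, this follows from (26) and Cauchy's estimates. Elsewhere it suffices to show $|uf|\lesssim g$.

By (21), we may use (15) with $G=\omega$, $\varphi=u$ and $\gamma_2=0$. With Lemma 1(c) and (16), this gives
$$|u(z)|\lesssim p_\omega(z)^{(m-1)/2}+e^{-cm}\qquad(z\in\omega,\ |z|\le r_0).$$
Lemma 1(b), (11) and $\sup|y|\to0$ then give $|u|\,|k|^{m-1}\lesssim1$. Since $|U(S)|\le(1-s/2)^m$, we get $|uf|\lesssim g$. This proves (27).

Finally, (27) and Fubini's theorem give
$$\mu\int_{B_{r_0}}|u(f-f_1)|s^\kappa\lesssim\int_{|\xi|<1/2}\frac{|\chi(\xi)|}{|\xi|^2}\left(m\int_{z\in B_{r_0}}\frac{|z|\,g(z)}{|z-\xi|}\right).$$
Rescaling $z$ by $\sqrt m$ shows that the bracket tends to zero as $\sqrt m\,|\xi|\to\infty$. By (21), it tends to zero uniformly where $\chi\ne0$. Since $\int_{B_{1/2}}|\chi|/s\lesssim Q$, the right side is $o(Q)$. This proves (25).

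### Step 7. Conclusion

Put $t=p^{-n}$, which is bounded above and away from zero by (11). Define
$$R=\|(Du-t\bar v)1_\omega\|,\qquad\mathcal D=R^2+Q+(t-1)^2/m.$$

We first show that $|u-u_B|\lesssim\rho\,g$ holds with
$$\rho^2=o(m\mathcal D).\tag{28}$$
If $m^2Q\to\infty$, take $\rho=m^{-1/2}$ and use (17).

If $m^2Q$ is bounded, use (18) with
$$\gamma_1=(Du-\bar v)1_\omega,\qquad\gamma_2=\bar v\chi+(\bar v-z^mF(s))1_B.$$
By (24), $\|v1_\omega\|\lesssim m^{-1/2}$, so $N_1\lesssim\sqrt{\mathcal D}$.

The definition of $v$ and (23) give $|v|(1+|z|)^\kappa\lesssim1$. Hence the term $\bar v\chi$ contributes $O(\sqrt Q)$ to $N_2$.

On $B$, the difference $|v-\bar z^mF(s)|$ is both $O(1)$ and $O(m|y|)$. Where $|y|\le(1-s)/4$, it is $O(m|y|e^{-cm(1-s)})$. Together these bounds give
$$|v-\bar z^mF(s)|\lesssim\frac{|y|}{1-s+1/m}.$$
For $1/2\le r\le1$, the mean of $|z-\xi|^{-1}$ over $|z|=r$ is $O\big(1+\log_+\frac1{|r-|\xi||}\big)$. Hence, uniformly in $\xi$,
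$$\int_{z\in B}\frac1{(1-s+1/m)\,|z-\xi|}\lesssim\log^2m.$$
With (12), this gives $N_2\lesssim\sqrt Q\log^2m$. Also $m\varepsilon\lesssim mQ^{1/3}\lesssim m^{1/3}$. So we may take
$$\rho=\sqrt{\mathcal D}+m^{1/3}(\log m)^2\sqrt Q,$$
and (28) holds.

Let $\mathcal J$ be the left side of (9). By (22),
$$\|Du\|^2=R^2+2t\mu\operatorname{Re}\int ufs^\kappa-t^2\|v1_\omega\|^2.$$
Insert (24), (25), (28) and the identity $a=Q-(\log t)/n$. This gives
$$\mathcal J\ge R^2+\Lambda Q+\frac\Lambda n\,(t^2-t-\log t)-\mu\|u-tu_B\|^2-o(\mathcal D).$$
By (6) and (28),
$$\mu\|u-tu_B\|^2=(t-1)^2\mu\|u_B\|^2+O\Big(\frac{\rho^2+\rho|t-1|}m\Big)=\frac\Lambda n(t-1)^2+o(\mathcal D).$$
Therefore
$$\mathcal J\ge R^2+\Lambda Q+\frac\Lambda n\,(t-1-\log t)-o(\mathcal D).$$
Since $t$ is bounded, $t-1-\log t\gtrsim(t-1)^2$. Since $\Lambda\to1$, it follows that $\mathcal J\ge Q/2$ for large $m$. This contradicts the choice of the sequence. Proposition 5, and with it Theorem A, is proved. ∎
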